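\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newcounter{example}[section]
\renewcommand{\theexample}{\arabic{section}.\arabic{example}}
\newenvironment{example}{\par\smallskip\refstepcounter{example}\noindent{\it Example \theexample.}}{\hfill$\blacksquare$\par\smallskip}
\newenvironment{proof}{\par\noindent{\bf Proof:}}{\hfill$\blacksquare$\par\medskip}
\newcommand{\E}{\mathbb{E}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sa}{\mathbb{S}}
\newcommand{\En}{\mathcal{E}}
\newcommand{\G}{\mathcal{G}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\HB}{\mathsf{H}}
\newcommand{\kk}{\mathfrak{k}}
\newcommand{\tor}{\mathfrak{t}}
\DeclareMathOperator{\Log}{Log}
\DeclareMathOperator{\mean}{mean}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Ent}{Ent}

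\title{\bf The Deconfined Phase of Yang-Mills Theory on Hyperbolic Group Lattices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Dimakis and M\"uller-Hoissen obtained a Yang-Mills action on every group lattice (Cayley graph) from its differential calculus. We construct a weak coupling phase of this theory, in infinite volume and for every nontrivial compact connected gauge group, on a class of lattices which includes the hypercubic lattice of four-dimensional hyperbolic space.

On this lattice weak homogeneous chromomagnetic fields are not screened. At every sufficiently weak coupling there is a continuum of mutually singular ergodic Gibbs states, labelled by their flux. At strong coupling the Gibbs state is unique. In particular, the pure $SU(2)$ and $SU(3)$ theories with Wilson's action have a phase transition. For semisimple gauge groups the state without flux has a global colour frame, and its rescaled curvature converges, as the coupling tends to zero, to free Maxwell fields with the Dirichlet propagator. This establishes a lattice version of the deconfined phase predicted for Yang-Mills theory in anti-de Sitter space.

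The main tool is a gauge covariant smearing of the links which contracts all locally generated fluctuations, including rare large ones.
\end{abstract}

\tableofcontents

\section{Introduction}

Lattice gauge theory \cite{Wilson} can be written as Yang-Mills theory for a noncommutative differential calculus on $\Z^d$ \cite{DMS}. Dimakis and M\"uller-Hoissen \cite{DMH} carried this over to an arbitrary \emph{group lattice}, that is, to the Cayley graph of a discrete group. Their calculus selects the biangles, triangles and quadrangles of the graph as plaquettes and builds an action from them. They left the analysis of the resulting models open, referring to work of Lechtenfeld and Samuel on related ones. The basic question is how the geometry of the group affects the phases of the theory.

For negative curvature there is a long-standing prediction. Callan and Wilczek \cite{CW} proposed hyperbolic space, the Euclidean form of anti-de Sitter space, as an infrared regulator. Aharony, Berkooz, Tong and Yankielowicz \cite{ABTY} argued that four-dimensional pure Yang-Mills theory in anti-de Sitter space is deconfined at weak coupling, and must undergo a phase transition as the coupling grows. Wilson loops cannot detect this, since area and perimeter are comparable. The deconfined phase is recognized instead by its gluons, by a global colour symmetry, and by the response of the interior to gauge fields imposed at infinity. The transition has been studied through analogous models, perturbation theory and the numerical bootstrap \cite{CDJK,CDDS,Boot}, and Ref.~\cite{CDDS} raises the problem of proving that it exists.

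Rigorous results in infinite volume are available at strong coupling \cite{OS,SZZ}, and at weak coupling for $U(1)$ and for finite gauge groups \cite{Guth,FS,AC}. For nonabelian Lie groups, the leading term of the weak coupling free energy on $\Z^d$ is known \cite{Chat}, and phase transitions have been established at nonzero temperature \cite{BS} and for modified actions \cite{vES}. On hyperbolic lattices, Series and Sinai \cite{SS} found uncountably many Gibbs states of the Ising model, and $\Z_2$ gauge models were treated in Ref.~\cite{JDKP}. Both works depend on the spins being discrete. We know of no earlier rigorous weak coupling result for a nonabelian Lie gauge group on a hyperbolic lattice of dimension greater than two.

We prove lattice counterparts of all three features of the deconfined phase. For every sufficiently large inverse coupling $\beta$ and every small flux $\phi$ in a certain subspace of the second cohomology, there is a Gibbs state $\mu_\phi$ from whose samples $\phi$ can be recovered up to conjugation (theorem~\ref{th:flux}). This holds however small $\phi$ is in comparison with the fluctuations. In flat space, by contrast, a constant chromomagnetic field is already classically unstable \cite{NO}. The state $\mu_0$ has a global colour frame and becomes a theory of free gluons as $\beta\to\infty$ (theorem~\ref{th:vacuum}). The lattice is fixed throughout, and no continuum limit is taken.

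Section~\ref{sec:fields} describes the model and its homogeneous abelian fields. Section~\ref{sec:disp} introduces the geometric hypothesis. We call a group ``dispersive'' if random points can be joined by very thinly spread random paths. Cocompact lattices of hyperbolic spaces of dimension $d\geq4$ and products of nonamenable groups have this property.

In section~\ref{sec:smear} these paths are used to smear gauge fields. The construction borrows from link smearing in numerical work \cite{APE} and from Gromov's random cones \cite{Gromov}. Its role resembles that of Hastings' local decoder for $\Z_2$ fields in hyperbolic space \cite{Hastings}.

Section~\ref{sec:temp} contains the central estimate: in a ``tempered'' state, smearing halves the distance to a weak abelian field. Temperedness is the well-known spectral property of factors of independent variables \cite{KT,LN,BV}, which also underlies Popa's rigidity theorem for cocycles of product groups \cite{Popa}.

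Section~\ref{sec:relax} produces Gibbs states from a heat bath dynamics, adapting the free energy argument of Holley \cite{Holley} in the form which Shriver \cite{Shriver} gave it for nonamenable groups. The main theorems follow in section~\ref{sec:phase}, and section~\ref{sec:concl} discusses their limitations.

\section{Gauge fields on a group lattice}
\label{sec:fields}

Throughout, $K\subset U(m)$ is a nontrivial compact connected Lie group with maximal torus $T$. The Lie algebras are $\kk$ and $\tor$, and $|\cdot|$ is the Hilbert-Schmidt norm.

\subsection{The action and its Gibbs states}

Let $S$ be a finite generating set of a group $G$, with $1\notin S$. A gauge field attaches $W_h(g)\in K$ to the arrow from $g$ to $gh$, for $h\in S$. With $W_{h,h'}(g)=W_h(g)W_{h'}(gh)$, the Lagrangian of Ref.~\cite{DMH}, section~6.1, is given by
\begin{align}
2m\,\mathcal L_{\rm YM}={}&\sum_{hh'=1}|W_{h,h'}-1|^2+\sum_{hh'\in S}|W_{h,h'}-W_{hh'}|^2 \nonumber\\
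&+\sum_{hh'=\hat h\hat h'\notin S\cup\{1\}}\frac{|W_{h,h'}-W_{\hat h,\hat h'}|^2}{2\,n(hh')}\,, \label{DMH}
\end{align}
where $n(g)$ counts the factorizations of $g$ into two elements of $S$. Each term measures the holonomy around a biangle, triangle or quadrangle. Filling in these polygons gives a 2-complex, which is simply connected when the corresponding relations present $G$.

More generally, a \emph{$G$-lattice} is a simply connected polygonal 2-complex $X$ on which $G$ acts freely with finitely many orbits of cells, together with invariant weights $w_p>0$ on the plaquettes. It is also an $H$-lattice for every subgroup $H$ of finite index. We write $V,E,P$ for the sets of sites, links and plaquettes, and $V_0,E_0,P_0$ for sets of orbit representatives. Orientations and base points of cells are fixed invariantly.

A gauge field is an element $W\in K^E$, and $W(\pi)$ is its ordered product along a path $\pi$. A gauge transformation $\gamma\in K^V$ acts on the link $e=(x,y)$ by $W^\gamma_e=\gamma_xW_e\gamma_y^{-1}$. Since $X$ is simply connected, for every closed path $\pi$ there are plaquettes $p_1,\ldots,p_n$ such that, for all $W$,
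\begin{equation}
|W(\pi)-1|\leq\sum_j|W(\partial p_j)-1|\,. \label{stokes}
\end{equation}
A \emph{state} is a probability measure on $K^E$. The formal action and the energy density of a state are
\begin{equation}
\Sa=\sum_{p\in P}w_p|W(\partial p)-1|^2\,,\qquad
\En(\mu)=\sum_{p\in P_0}w_p\int|W(\partial p)-1|^2\,d\mu\,.
\end{equation}
This covers both (\ref{DMH}) and Wilson's action. Two states are \emph{equivalent} if they agree on gauge invariant functions. This means that they have the same average over the compact group $K^V$.

For finite $I\subset E$, the heat bath kernel $\HB_I$ resamples the links in $I$, given the others, with density proportional to $e^{-\beta\Sa}$ with respect to Haar measure. A \emph{Gibbs state} is a state invariant under all $\HB_I$. It suffices to check this for single links (Ref.~\cite{Georgii}, theorem~1.33). Gibbs states are invariant under finitely supported gauge transformations and hence, by continuity, under all of them. For small $\beta$ the Gibbs state is unique by Dobrushin's criterion (Ref.~\cite{Georgii}, chapter~8).

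\subsection{Homogeneous abelian fields}

Let $d$ be the cellular coboundary. Since $X$ is simply connected, closed 1-cochains are exact, and
\[
H^2(G;\R)=\{dA\,|\,dA\mbox{ is $G$-invariant}\}\,/\,\{d\alpha\,|\,\alpha\mbox{ is $G$-invariant}\}\,,
\]
where $A$ and $\alpha$ are real 1-cochains on $X$.

A \emph{background} is a field $B=\exp A$, given together with a $\tor$-valued 1-cochain $A$ for which $dA$ is $G$-invariant. Its \emph{strength} is $t=\max_p|dA(p)|$ and its \emph{flux} is the class of $dA$ in $H^2(G;\R)\otimes\tor$. For such a class we set
\[
\|\phi\|^2=\min_{F\in\phi}\sum_{p\in P_0}w_p|F(p)|^2\,.
\]
The minimizer is linear in $\phi$. We write it as $dA_\phi$, with $A_\phi$ also linear in $\phi$, and put $B_\phi=\exp A_\phi$.

A real class $\omega$ is \emph{virtually divisible} if, for every $n\geq1$, the class $\omega/n$ becomes integral on some subgroup of finite index. Let $\V\subset H^2(G;\R)$ be the real span of these classes. It contains the cup product of any two homomorphisms $f,f':G\to\Z$, since $f/n$ is integral on $f^{-1}(n\Z)$.

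\begin{lemma}
\label{lem:periodic}
Every $\phi\in\V\otimes\tor$ is a limit of classes $\phi'$ for which $B_{\phi'}$ is gauge equivalent to a field invariant under a subgroup of finite index.
\end{lemma}
\begin{proof}
Rational multiples of virtually divisible classes are virtually divisible. Hence the sums $\phi'=\sum_j\omega_j\otimes Y_j$ with $\omega_j$ virtually divisible and $\exp Y_j=1$ are dense. All $\omega_j$ are integral on some subgroup $H$ of finite index, so $dA_{\phi'}=\sum_jn_jY_j+d\alpha$ with integer cochains $n_j$ and an $H$-invariant $\tor$-valued $\alpha$. The $T$-valued field $B_{\phi'}\exp(-\alpha)$ has trivial holonomy around all plaquettes and is therefore a pure gauge.
\end{proof}

\section{Dispersive groups}
\label{sec:disp}

For a finitely supported real function $f$ on $G$, let $\|f\|_\lambda$ be its norm as a convolution operator on $\ell^2(G)$. Left and right convolution give the same norm. It is translation invariant, and $|f|\leq f'$ implies $\|f\|_\lambda\leq\|f'\|_\lambda$.

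A group $G$ with a word metric will be called \emph{dispersive} if, for every finite $\Sigma\subset G$ and every $\epsilon>0$, there are a finitely supported probability measure $\zeta$ and an integer $L\geq1$ with the following property. For each $s\in\Sigma\cup\{1\}$ there is a random sequence $g_0,\ldots,g_L$ in $G$, with steps of length at most one, such that $g_0$ and $s^{-1}g_L$ are independent with law $\zeta$ and
\begin{equation}
\|{\rm law}(g_l)\|_\lambda\leq\epsilon/L\qquad(0\leq l\leq L)\,. \label{disp}
\end{equation}
If $g'\in g\Sigma'$ almost surely, for a finite set $\Sigma'$, then ${\rm law}(g')\leq{\rm law}(g)*1_{\Sigma'}$. Bounded displacements therefore change these norms only by bounded factors. In particular, it suffices that the steps be bounded independently of $\epsilon$, and the choice of word metric is irrelevant.

\begin{lemma}
\label{lem:hyp}
A group which acts properly and cocompactly by isometries on hyperbolic space $\mathbb H^d$, $d\geq4$, is dispersive.
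\end{lemma}
\begin{proof}
Put $Q=d-1$. Fix $o\in\mathbb H^d$ and $b$ such that every point is within distance $b$ of the orbit $Go$. The shell $\Sigma_r=\{g\,|\,r-b\leq{\rm dist}(o,go)\leq r+b\}$ has cardinality comparable to $e^{Qr}$.

Let $f$ be the $Q/2$-th power of the height in the upper half-space model. The mean of $f$ over a sphere of radius $r$ is $\Xi(r)$ times its value at the centre, where Harish-Chandra's spherical function satisfies $\Xi(r)\leq C(1+r)e^{-Qr/2}$ \cite{HC}. Since $f$ changes by bounded factors over bounded distances, $\sum_{g'\in g\Sigma_r}f(g'o)\leq Ce^{Qr}\Xi(r)f(go)$. As $\Sigma_r$ is symmetric, Schur's test gives
\begin{equation}
\|1_{\Sigma_r}\|_\lambda\leq C(1+r)\,e^{Qr/2}\,. \label{shell}
\end{equation}

Let $\zeta$ be uniform on $\Sigma_r$, and choose the two end points of the sequence as required. Their images in $Go$ lie at bounded distance from the sphere of radius $r$ about $o$. Project each radially to this sphere and replace it by a uniform point of the sphere within distance one. The resulting two points are independent and have bounded densities with respect to normalized area. Join them by the shorter great circle arc, traversed at constant speed in unit time. If they were uniform, then by rotation invariance so would be the position at each time. Hence this position has bounded density.

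The arc has length at most $\pi\sinh r$. Sample it at $\lceil e^r\rceil$ equally spaced times, including both ends, and round each sample to a nearest orbit point. Together with the end points this gives a sequence with bounded steps. The law of each rounded point is at most $Ce^{-Qr}1_{\Sigma_r}$. By (\ref{shell}),
\[
L\,\|{\rm law}(g_l)\|_\lambda\leq C(1+r)\,e^{(1-Q/2)r}\,,
\]
which tends to zero because $Q>2$.
\end{proof}

\begin{lemma}
\label{lem:prod}
The product of two finitely generated nonamenable groups is dispersive.
\end{lemma}
\begin{proof}
Let $\zeta=\zeta_1\times\zeta_2$, where $\zeta_i$ is the law of $n$ steps of simple random walk on the $i$-th factor. By Kesten's theorem \cite{Kesten}, $\|\zeta_i\|_\lambda\leq\theta^n$ with $\theta<1$. Join the end points by first moving the first coordinate along a geodesic and then the second, padding both stages to a fixed length $O(n)$. At each time the two coordinates are independent, and the law of one of them is a translate of $\zeta_1$ or $\zeta_2$. Thus $L\,\|{\rm law}(g_l)\|_\lambda=O(n\theta^n)$.
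\end{proof}

The groups $G$ in the following examples are dispersive and have $\V\neq0$. Being finitely generated and linear, they are also residually finite.

\begin{example}
\label{ex:120}
Let $S$ consist of the reflections in the facets of the right-angled 120-cell in $\mathbb H^4$, and let $\Gamma$ be the group which they generate. Its defining relations are $h^2=1$ and, for adjacent facets, $hh'=h'h$. These are biangles and quadrangles, so (\ref{DMH}) defines a $\Gamma$-lattice. Merging antiparallel arrows turns its graph into that of the tessellation $\{4,3,3,5\}$ of $\mathbb H^4$ by hypercubes, with five around each square. We call this the \emph{hyperbolic hypercubic lattice}.

The commutator subgroup $G$ of $\Gamma$ has finite index and is torsion-free, so the 2-skeleton of the tessellation, with Wilson's action, is a $G$-lattice. The five facets which meet a given pentagonal face in one of its edges generate a right-angled pentagon group, and deleting all other generators retracts $\Gamma$ onto it. Hence $G$ retracts onto its commutator subgroup, which is the group of a closed orientable surface. The fundamental class of this surface is a cup product of integral classes of degree one. Its pull-back is a nonzero element of $\V$.
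\end{example}

\begin{example}
\label{ex:arith}
For every $d\geq4$ there are cocompact arithmetic lattices in $SO(d,1)$ defined by quadratic forms. They contain totally geodesic surface groups. By Ref.~\cite{BHW}, a subgroup $G$ of finite index retracts onto a subgroup of finite index of such a surface group. As before, $\V\neq0$.
\end{example}

\begin{example}
\label{ex:prod}
Let $G$ be the product of two closed orientable surface groups of genus at least two, so that the geometry is $\mathbb H^2\times\mathbb H^2$. The cup product of nonzero homomorphisms from the two factors to $\Z$ is a nonzero element of $\V$.
\end{example}

From now on $G$ is dispersive and $X$ is a $G$-lattice. The letter $c$ denotes constants depending only on $G$, $X$ and $K$.

\begin{lemma}
\label{lem:routing}
For every $\epsilon>0$ there are a finite probability space $J$ and, for $i,j\in J$, equivariant families of sites $u_x(i)$, of paths $\pi_x(i,j)$ from $u_x(i)$ to $u_x(j)$ for $x\in V$, and of paths $\pi_e(i,j)$ from $u_x(i)$ to $u_y(j)$ for $e=(x,y)\in E$, such that the following holds for independent random $i,j$.\\
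(1) For $z\in V\cup E$, the expected number $\kappa_z(e')$ of traversals of a link $e'$ by $\pi_z(i,j)$ satisfies
\begin{equation}
\sum_{e_0\in E_0}\|g\mapsto\kappa_z(ge_0)\|_\lambda\leq\epsilon\,. \label{kappa}
\end{equation}
(2) The operator $(M\alpha)(e)=\E_{i,j}\,\alpha(\pi_e(i,j))$ maps $G$-invariant 1-cochains to closed ones.
\end{lemma}
\begin{proof}
Fix a site $o$, and define $\hat x\in G$ by $x\in\hat xV_0$. Apply (\ref{disp}), with a parameter $\epsilon'$, to $s=1$ and to $s=\hat x^{-1}\hat y$ for $(x,y)\in E_0$. Connect consecutive sites $\hat xg_lo$ by translates of finitely many fixed paths. For each $z\in V_0\cup E_0$ this gives a random path of length at most $cL$ from $\hat xuo$ to $\hat yvo$. Here $u,v$ are independent with law $\zeta$, and $x=y=z$ if $z$ is a site. The left side of (\ref{kappa}) is at most $c\epsilon'$.

On the finite-dimensional space of invariant 1-cochains, $M$ has norm at most $cL$. It preserves closed cochains, since $Md\psi$ is the coboundary of $x\mapsto\E\,\psi(\hat xuo)$. Let $\Pi$ be a fixed projection onto the closed ones. Then $(\Pi-1)M$ vanishes on $\ker d$, so that
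\[
((\Pi-1)M\alpha)(e)=\sum_{p\in P_0}n_{e,p}\,d\alpha(p)\,,\qquad|n_{e,p}|\leq cL\,.
\]
For each $p\in P_0$, insert a loop at the start of the path for $e$. It goes from $\hat xuo$ to the plaquette $\hat xup$ along a translate of a fixed path, winds around it, and returns. The winding number is a random integer within distance one of $n_{e,p}$ and with mean $n_{e,p}$. On invariant cochains this replaces $M$ by $\Pi M$. It adds at most $cL\|\zeta\|_\lambda\leq c\epsilon'$ to the left side of (\ref{kappa}). Now take $\epsilon'$ small.

All these random objects take finitely many values. Let $i\in J$ consist of a $\zeta$-distributed element $u(i)$ and, independently, of one sample of each path conditioned on each value of $(u,v)$. Put $u_x(i)=\hat xu(i)o$, let $\pi_z(i,j)$ be the sample stored in $i$ for $(u(i),u(j))$, and extend by translation.
\end{proof}

We also choose, equivariantly, paths $\rho_x(i)$ from $x$ to $u_x(i)$. These data together will be called a \emph{routing}. Constants denoted by $C$ may depend on the routing, whereas those denoted by $c$ do not.

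\section{Smearing of gauge fields}
\label{sec:smear}

Choose $r_0>0$ so small that, for $Z\in K$ with $|Z-1|<r_0$, the principal logarithm lies in $\kk$ and has norm at most $2|Z-1|$. Let $\Log Z$ be this logarithm if $|Z-1|<r_0$, and zero otherwise. For a family $Z_i\in K$ indexed by an ordered finite probability space, let $Z_*$ be the first member which minimizes $\E_i|Z_i-Z_*|$, and put
\begin{equation}
\mean_iZ_i=\exp\big(\E_i\Log(Z_iZ_*^{-1})\big)\,Z_*\,.
\end{equation}

\begin{lemma}
\label{lem:mean}
For $k,k'\in K$ we have $\mean_i(kZ_ik')=k\,(\mean_iZ_i)\,k'$ and
\[
|\mean_iZ_i-k|\leq7\,\E_i|Z_i-k|\,.
\]
\end{lemma}
\begin{proof}
The identity holds since the norm is bi-invariant and $\Log$ commutes with conjugation. Put $s=\E_i|Z_i-k|$. Then $\E_i|Z_i-Z_*|\leq\E_{i,j}|Z_i-Z_j|\leq2s$. Hence $|Z_*-k|\leq3s$ and $|\mean_iZ_i-Z_*|\leq4s$.
\end{proof}

Fix orders on $J$ and $J\times J$. Given $W$ and a site $x$, let $i_x$ be the first $i\in J$ which minimizes the gauge invariant quantity
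\begin{equation}
\E_{j,k}\,\big|W(\pi_x(i,j))\,W(\pi_x(j,k))-W(\pi_x(i,k))\big|\,. \label{select}
\end{equation}
Then $U_x(j)=W(\rho_x(i_x))\,W(\pi_x(i_x,j))$ is a parallel transport between $x$ and $u_x(j)$. The \emph{smeared field} is
\begin{equation}
\Psi(W)_e=\mean_{j,k}\big(U_x(j)\,W(\pi_e(j,k))\,U_y(k)^{-1}\big)\,,\qquad e=(x,y)\,.
\end{equation}
The map $\Psi$ is Borel, has finite range, and commutes with translations and gauge transformations. By lemma~\ref{lem:mean} and (\ref{stokes}),
\begin{equation}
|\Psi(W)_e-W_e|\leq C\sum_{{\rm dist}(p,e)\leq C}|W(\partial p)-1|\,. \label{move}
\end{equation}

The linear counterpart of $\Psi$ is
\begin{equation}
\Lambda A=MA-d\,\Theta A\,,\qquad(\Theta A)(x)=\E_j\,A(\rho_x(j))\,. \label{Lambda}
\end{equation}
Since $(\Lambda A-A)(e)$ is an average of sums of $A$ around closed paths,
\begin{equation}
\Lambda A=A+N\,dA \label{N}
\end{equation}
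with an equivariant linear operator $N$ of finite range. We call a background $\exp A$ \emph{balanced} if $d\Lambda A=dA$.

\begin{lemma}
\label{lem:balanced}
If $\exp A$ is a background of strength $t$, then $\alpha=\Lambda A-A$ is $G$-invariant, $|\alpha|\leq Ct$, and $\exp\Lambda A$ is a balanced background with the same flux.
\end{lemma}
\begin{proof}
The statements about $\alpha$ and the flux follow from (\ref{N}). Moreover, $d\Lambda(\Lambda A)-d\Lambda A=dM\alpha=0$ by lemma~\ref{lem:routing}.
\end{proof}

To compare $W$ with a background $B=\exp A$ of strength $t$, we put
\begin{gather}
r_e=|W_e-B_e|\,,\qquad a_e=\Log(W_eB_e^{-1})\,,\\
\gamma_x^{-1}=\mean_j\big(U_x(j)\,B(\rho_x(j))^{-1}\big)\,,\qquad\Phi(W)=\Psi(W)^\gamma\,. \label{gamma}
\end{gather}
Let $\N_e$ be the finite connected set of links formed by $e=(x,y)$ and all paths which the routing attaches to $x$, $y$ and $e$. We write $R_e=\sum_{e'\in\N_e}r_{e'}$ and $\kappa_z(r)=\sum_{e'}\kappa_z(e')\,r_{e'}$.

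If a $T$-valued gauge transformation $\exp\psi$ is applied to both $W$ and $B$, then $A$ becomes $A-d\psi$, the $r_e$ are unchanged, and $\Phi(W)$, $W^\gamma$ and $\exp\Lambda A$ undergo the same transformation. For a given link $e$ we may thus make $A$ vanish on a spanning tree of $\N_e$. Its other values there are sums of boundedly many terms $\pm dA(p)$, so $|A|\leq Ct$ on $\N_e$. We call such a gauge \emph{adapted} to $e$.

\begin{lemma}
\label{lem:local}
In a gauge adapted to $e=(x,y)$, every field $W$ satisfies
\begin{equation}
|\Phi(W)_e-1|\leq c\,\big(\kappa_x(r)+\kappa_y(r)+\kappa_e(r)\big)+Ct\,. \label{large}
\end{equation}
If $t$ and $R_e$ are at most $1/C$, then also
\begin{equation}
\big|\Phi(W)_e-\exp(\Lambda A)(e)-(Ma)(e)\big|\leq C\,(t+R_e)\,R_e\,. \label{small}
\end{equation}
\end{lemma}
\begin{proof}
Put $s_z=\E_{j,k}|W(\pi_z(j,k))-1|$, so that $s_z\leq\kappa_z(r)+Ct$. The minimum of (\ref{select}) is at most its average over $i$, hence at most $3s_x$. It follows that $\E_{j,k}|U_x(j)-U_x(k)|\leq4s_x$, and lemma~\ref{lem:mean} gives
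\[
\E_k|\gamma_xU_x(k)-1|=\E_k|\gamma_x^{-1}-U_x(k)|\leq28s_x+Ct\,.
\]
The same holds at $y$. Since $\Phi(W)_e$ is the mean of the products $\gamma_xU_x(j)\,W(\pi_e(j,k))\,(\gamma_yU_y(k))^{-1}$, another application of lemma~\ref{lem:mean} proves (\ref{large}).

For (\ref{small}), freeze $i_x$, $i_y$ and the indices of $Z_*$ in the three means which occur. For each of these finitely many choices, $\Phi(W)_e$ is given near zero by a smooth function $f(a,A)$ of the values on $\N_e$, where $W=e^ae^A$. On elements of $T$ near $1$, a mean is the exponential of the averaged logarithms. Near $1$ in $K$ it agrees with the ordinary average to first order. In both computations the contributions of $U_x$ and $U_y$ to $\Psi$ cancel against their contributions to $\gamma_x$ and $\gamma_y$. For every choice of indices we obtain
\[
f(0,A)=\exp(\Lambda A)(e)\,,\qquad\partial_af(0,0)\,a=(Ma)(e)\,.
\]
Taylor's formula now gives (\ref{small}).
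\end{proof}

\section{Tempered states}
\label{sec:temp}

Let $\G_B\subset T^V\rtimes G$ be the stabilizer of a background $B=\exp A$. Every translate of $A$ differs from $A$ by an exact cochain. Hence $\G_B$ is an extension of $G$ by the constant transformations $T$. It is the group of magnetic translations, and it does not change if a $G$-invariant $\tor$-valued cochain is added to $A$. Let $\lambda$ be its regular representation.

A probability preserving action of $\G_B$ is \emph{tempered} if
\begin{equation}
\Big\|\sum_ic_i\,f\circ\sigma_i^{-1}\Big\|_2\leq\Big\|\sum_ic_i\,\lambda(\sigma_i)\Big\|\;\|f\|_2 \label{tempered}
\end{equation}
for all $f\in L^2$ of mean zero and all finite families $c_i\in\mathbb C$, $\sigma_i\in\G_B$. A $\G_B$-invariant state $\nu$ with this property will be called \emph{$B$-tempered}. Its distance from $B$ is
\[
\delta(\nu)=\max_e\|r_e\|_2\,.
\]

Each $g\in G$ has a lift $\sigma\in\G_B$ with $r_{ge_0}=r_{e_0}\circ\sigma^{-1}$ and $a_{ge_0}=a_{e_0}\circ\sigma^{-1}$, for a given link $e_0$. Indeed, the gauge part of a lift can be normalized to $1$ at any one site. The operator $\lambda(\sigma)$ permutes the $L^2$-spaces of the cosets of $T$ in the same way as $g$ permutes $G$. With a bar denoting expectation, (\ref{tempered}) therefore implies
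\begin{equation}
\Big\|\sum_ek(e)\,(f_e-\bar f_e)\Big\|_2\leq2\,\delta(\nu)\sum_{e_0\in E_0}\big\|g\mapsto|k(ge_0)|\big\|_\lambda \label{gap}
\end{equation}
for $f=r$ or $f=a$ and every finitely supported $k:E\to\R$. If $B=1$, then $\G_B=T\times G$, the lifts are ordinary translations, and $|k|$ may be replaced by $k$.

\begin{lemma}
\label{lem:closure}
Factors of tempered actions are tempered, and weak limits of $B$-tempered states are $B$-tempered. Temperedness is also preserved if one adjoins, in an invariant way, one variable for each link, these variables being conditionally independent given the old ones.
\end{lemma}
\begin{proof}
The first statement is clear. For the second, apply (\ref{tempered}) to $f-\bar f$ with $f$ continuous, pass to the limit, and use density in $L^2$.

For the third, let $\E_e$ integrate out the new variable at $e$. These operators are commuting orthogonal projections. The new $L^2$-space is the orthogonal sum, over finite $I\subset E$, of the ranges $L^2_I$ of $\prod_{e\in I}(1-\E_e)\prod_{e\notin I}\E_e$. Here $L^2_\emptyset$ is the old space, and a lift of $g$ maps $L^2_I$ to $L^2_{gI}$. The stabilizer of a nonempty $I$ in $\G_B$ is compact and open. So the complement of $L^2_\emptyset$ is a sum of representations induced from compact subgroups, and is contained in a multiple of $\lambda$.
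\end{proof}

\begin{theorem}
\label{th:contract}
There are a routing and a number $\delta_0>0$ with the following property. Let $B$ be a balanced background of strength at most $\delta_0$, and let $\nu$ be $B$-tempered with $\delta(\nu)\leq\delta_0$. Then there are $B$-tempered states $\nu'$, equivalent to $\Psi_*\nu$, and $\nu''$, equivalent to $\nu$, such that
\begin{equation}
\delta(\nu')\leq\tfrac12\,\delta(\nu)\,,\qquad\delta(\nu'')\leq\tfrac12\,\delta(\nu)+C\,\En(\nu)^{1/2}\,.
\end{equation}
\end{theorem}
\begin{proof}
Write $\delta=\delta(\nu)$. The expectation $\bar a$ is $G$-invariant. Its values are fixed by $\Ad T$ and hence lie in $\tor$. By lemma~\ref{lem:routing}, $M\bar a$ is closed, and $|M\bar a|\leq C\delta$. We compare $\Phi(W)$ with the background
\[
B'=\exp(\Lambda A+M\bar a)\,.
\]
Fix $e=(x,y)$ and pass to an adapted gauge. This changes neither $\bar a$ nor $|\Phi(W)_e-B'_e|$. Let $\delta_0\leq\tau\leq1/C$. On the event $R_e\leq\tau$, (\ref{small}) yields
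\[
|\Phi(W)_e-B'_e|\leq|M(a-\bar a)(e)|+C\tau R_e+C\delta_0\delta\,.
\]
On the event $R_e>\tau$ we use (\ref{large}), together with $\kappa_z(\bar r)\leq C\delta_0$, $|B'_e-1|\leq C\delta_0$ and $1<R_e/\tau$, and obtain
\[
|\Phi(W)_e-B'_e|\leq c\sum_{z=x,y,e}|\kappa_z(r-\bar r)|+C\delta_0R_e/\tau\,.
\]
The coefficients of $M$ at $e$ are bounded in absolute value by $\kappa_e$. So (\ref{gap}) and (\ref{kappa}) bound the $L^2$-norm of the first term on each right side by $c\epsilon\delta$. Since $\|R_e\|_2\leq C\delta$,
\begin{equation}
\|\Phi(W)_e-B'_e\|_2\leq(c\epsilon+C\tau+C\delta_0/\tau)\,\delta\,.
\end{equation}
We choose first $\epsilon$ and the routing, then $\tau$, and then $\delta_0$, so that the bracket is at most $1/2$. By (\ref{move}), also $\|W^\gamma_e-B'_e\|_2\leq\delta/2+C\En(\nu)^{1/2}$.

The maps $\Phi$ and $W\mapsto W^\gamma$ commute with $\G_B=\G_{B'}$, so the laws of $\Phi(W)$ and $W^\gamma$ are $B'$-tempered. Since $B$ is balanced, $\Lambda A+M\bar a=A+d\psi$ for some $\tor$-valued $\psi$. The deterministic gauge transformation $\exp\psi$ takes $B'$ to $B$ and conjugates $\G_{B'}$ onto $\G_B$. Applied to the two laws, it gives $\nu'$ and $\nu''$.
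\end{proof}

We fix such a routing for the rest of the paper. On square summable 1-cochains, $M$ is a finite matrix of convolution operators of norm at most $\epsilon$, so we may also require $\|M\|\leq1/2$ there. We take $\delta_0$ so small that $\exp$ is injective on the closed ball of radius $\delta_0$ in $\kk$.

\section{Relaxation to Gibbs states}
\label{sec:relax}

Let $\beta\geq2$, and put $q=1/\beta$ and $\eta=(\log\beta/\beta)^{1/2}$. One step $\HB$ of the dynamics is defined as follows. Mark each link independently with probability $q$. Let $I$ be the set of marked links which share no plaquette with another marked link, and resample the links of $I$ independently with their heat bath kernels. The kernel $\HB$ has finite range, acts weakly continuously on states, and commutes with translations and gauge transformations. It preserves temperedness, by lemma~\ref{lem:closure} applied first to the marks and then to the new links. Moreover,
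\begin{equation}
\delta(\nu\HB)\leq\delta(\nu)+c\beta^{-1/2}\,. \label{step}
\end{equation}

In the initial state $\mu^{(0)}$ the links are independent, and $W_e$ is Haar uniform in the ball of radius $\beta^{-1/2}$ about $(B_\phi)_e$. The states $\mu^{(n)}=\mu^{(0)}\HB^n$ are all $B_\phi$-tempered by lemma~\ref{lem:closure}.

\begin{lemma}
\label{lem:relax}
Let $G$ be residually finite and $\phi\in\V\otimes\tor$. Then $\En(\mu^{(n)})^{1/2}\leq\|\phi\|+c\eta$ for all $n$, and every weak limit point of $\mu^{(n)}$ is a Gibbs state.
\end{lemma}
\begin{proof}
Let $D$ be a finite set containing a link $e$ and all links which share a plaquette with $e$. Let $\Delta_l$ be the total variation distance between the marginals of $\mu^{(l)}$ and $\mu^{(l)}\HB_{\{e\}}$ on $K^D$. We claim that
\begin{equation}
\beta\En(\mu^{(n)})+2q(1-q)^{|D|}\sum_{l<n}\Delta_l^2\leq\beta\En(\mu^{(0)})+c\log\beta\,. \label{dissipation}
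\end{equation}
Since $|e^Y-1|\leq|Y|$ on $\kk$, we have $\En(\mu^{(0)})^{1/2}\leq\|\phi\|+c\beta^{-1/2}$. So the claim gives the energy bound. It also gives $\Delta_l\to0$, so that limit points are invariant under every $\HB_{\{e\}}$.

For fixed $n$, the left side of (\ref{dissipation}) is lower semicontinuous in $\phi$ and the right side is continuous. Neither changes under a deterministic gauge transformation. By lemma~\ref{lem:periodic} we may thus assume that the initial field is invariant under a subgroup $H$ of finite index. By residual finiteness we can shrink $H$ until $X\to H\backslash X$ is injective on all balls of a prescribed radius. Run the same dynamics on the finite complex $H\backslash X$, with laws $\tilde\mu^{(l)}$. If the radius is large enough, then up to time $n$ the marginals on plaquettes and on translates of $D$ are those of $\mu^{(l)}$. Since $\mu^{(l)}$ is translation invariant up to gauge transformations, all translates of $(e,D)$ give the same $\Delta_l$.

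On the finite complex, consider the convex functional
\[
\mathcal F(\mu)=\Ent(\mu\,|\,{\rm Haar})+\beta\int\Sa\,d\mu\,,
\]
where $\Ent\geq0$ is relative entropy. Up to a constant, $\mathcal F$ is the relative entropy with respect to the Gibbs measure. The chain rule gives
\[
\mathcal F(\mu)-\mathcal F(\mu\HB_I)=\Ent(\mu\,|\,\mu\HB_I)\,.
\]
Given the links outside $I$, those in $I$ are independent under $\mu\HB_I$. By superadditivity, the right side is at least the sum over $e'\in I$ of the relative entropies of the marginals on $\{e'\}\cup I^c$.

Suppose that $ge$ is the only marked link in $gD$, which has probability at least $q(1-q)^{|D|}$. Then $ge\in I$, and $\mu\HB_I$ agrees on $gD$ with $\mu\HB_{\{ge\}}$. For $\mu=\tilde\mu^{(l)}$, Pinsker's inequality bounds the term for $e'=ge$ below by $2\Delta_l^2$. Averaging over the marks and using convexity, we find
\[
\mathcal F(\tilde\mu^{(l+1)})\leq\mathcal F(\tilde\mu^{(l)})-2q(1-q)^{|D|}\,[G:H]\,\Delta_l^2\,.
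\]
Finally, $\mathcal F(\tilde\mu^{(n)})\geq[G:H]\,\beta\En(\mu^{(n)})$, and the initial relative entropy is at most $c\log\beta$ per link. Summation over $l$ proves (\ref{dissipation}).
\end{proof}

\section{The weak coupling phase}
\label{sec:phase}

\subsection{States with flux}

We say that fields $W^k$ converge to $B$ \emph{up to gauge} if $\min_\gamma\sum_{e\in D}|(W^k)^\gamma_e-B_e|\to0$ for every finite $D\subset E$.

\begin{theorem}
\label{th:flux}
Let $G$ be residually finite and dispersive, $X$ a $G$-lattice, and $K$ a nontrivial compact connected Lie group. There are $\beta_0$, $t_0>0$ and $C$ such that, for every $\beta\geq\beta_0$ and every $\phi\in\V\otimes\tor$ with $\|\phi\|\leq t_0$, there is a $G$-invariant ergodic Gibbs state $\mu_\phi$ with the following properties.\\
(1) Almost surely, $\Psi^k(W)$ converges up to gauge to $\exp\Lambda A_\phi$. The states $\mu_\phi$ and $\mu_{\phi'}$ are mutually singular unless $\phi'=\Ad_k\phi$ for some $k\in K$.\\
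(2) The field retains its classical energy, in the sense that
\[
\big|\En(\mu_\phi)^{1/2}-\|\phi\|\big|\leq C\big(\|\phi\|^2+(\log\beta/\beta)^{1/2}\big)\,.
\]
(3) For every real gauge invariant $f\in L^2(\mu_\phi)$ and every finite $\Sigma\subset G$,
\[
\sum_{g\in\Sigma}|{\rm Cov}(f,f\circ g^{-1})|\leq\|1_\Sigma\|_\lambda\,{\rm Var}(f)\,.
\]
\end{theorem}
\begin{proof}
Let $A=\Lambda A_\phi$ and $B=\exp A$. By lemma~\ref{lem:balanced}, $B$ is balanced, has strength $t\leq C\|\phi\|$, and satisfies $\G_B=\G_{B_\phi}$. Distances are measured from $B$. Define
\[
\nu^{(0)}=\mu^{(0)}\,,\qquad\nu^{(n+1)}=(\nu^{(n)}\HB)''
\]
by means of theorem~\ref{th:contract}. Then $\nu^{(n)}$ is equivalent to $\mu^{(n)}$. By (\ref{step}) and lemma~\ref{lem:relax},
\[
\delta(\nu^{(0)})\leq C(\|\phi\|+\eta)\,,\qquad\delta(\nu^{(n+1)})\leq\tfrac12\,\delta(\nu^{(n)})+C(\|\phi\|+\eta)\,.
\]
Inductively, $\delta(\nu^{(n)})\leq2C(\|\phi\|+\eta)$. If $t_0$ is small and $\beta_0$ is large, this keeps every step within the range of theorem~\ref{th:contract}.

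Choose a subsequence along which $\mu^{(n)}\to\mu_\phi$ and $\nu^{(n)}\to\nu$. The limits are equivalent and $B$-tempered, and
\begin{equation}
\delta(\nu)\leq C(\|\phi\|+\eta)\leq\delta_0\,. \label{close}
\end{equation}
By lemma~\ref{lem:relax}, $\mu_\phi$ is a Gibbs state. It is invariant under $\G_B$ and under gauge transformations, hence under $G$.

To obtain (3), apply (\ref{tempered}) with the signs of the covariances as coefficients. For ergodicity, let $f\in L^2$ be $G$-invariant. Then $f(W^\gamma)$ is an invariant function on the product of $\mu_\phi$ with the mixing Bernoulli shift $K^V$, so it does not depend on $\gamma$. Thus $f$ is gauge invariant, and (\ref{tempered}) gives $\|f-\bar f\|_2\leq\|\zeta\|_\lambda\|f-\bar f\|_2$. As $\zeta$ can be chosen with $\|\zeta\|_\lambda<1$, $f$ is constant.

Repeated use of theorem~\ref{th:contract} gives $B$-tempered states $\nu_k$, equivalent to $\Psi^k_*\mu_\phi$, with
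\begin{equation}
\delta(\nu_k)\leq2^{-k}\delta(\nu)\,. \label{iterate}
\end{equation}
Hence $\min_\gamma\sum_{e\in D}|\Psi^k(W)^\gamma_e-B_e|$ has expectation at most $2^{-k}|D|\delta_0$ in $\mu_\phi$. This is summable, which proves almost sure convergence.

The map $\Psi$ does not depend on $\phi$. So if $\mu_\phi$ and $\mu_{\phi'}$ are not mutually singular, some sequence converges up to gauge both to $B$ and to $\exp A'$, where $A'=\Lambda A_{\phi'}$. By compactness of $K^V$ these fields are gauge equivalent. Their holonomies around all loops based at one site are then conjugate by a single $k\in K$. The fields are abelian, so we may use loops which run to a plaquette, around it and back, and find $\exp dA'(p)=\exp\Ad_kdA(p)$ for all $p$. By the choice of $\delta_0$, $dA'=\Ad_kdA$. This proves (1).

The upper bound in (2) follows from lemma~\ref{lem:relax}. For the lower bound, fix $p$ and a gauge with $|A|\leq Ct$ on $\partial p$. There $W_e=1+A(e)+a_e+O(t^2+r_e^2)$ for all values of $r_e$, and thus
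\[
\int W(\partial p)\,d\nu-1=d(A+\bar a)(p)+O(t^2+\delta(\nu)^2)\,.
\]
The cochain $d(A+\bar a)$ represents $\phi$. Jensen's inequality and (\ref{close}) now give $\En(\mu_\phi)^{1/2}\geq\|\phi\|-C(\|\phi\|+\eta)^2$.
\end{proof}

\noindent{\bf Corollary.}
\emph{On the four-dimensional hyperbolic hypercubic lattice, with Wilson's action or the action (\ref{DMH}), pure Yang-Mills theory has a phase transition for every nontrivial compact connected gauge group. The Gibbs state is unique for small $\beta$, and for every sufficiently large $\beta$ there is a continuum of mutually singular Gibbs states. The same holds on all $G$-lattices of the groups in examples~\ref{ex:arith} and~\ref{ex:prod}.}
\begin{proof}
In these examples $\V\neq0$, and fluxes of different norm are not conjugate. Uniqueness for small $\beta$ was noted in section~\ref{sec:fields}.
\end{proof}

\noindent{\em Remark.} In $\mathbb H^d$, property (3) and (\ref{shell}) show that the average of $|{\rm Cov}(f,f\circ g^{-1})|$ over the shell $\Sigma_r$ is at most $C(1+r)e^{-(d-1)r/2}\,{\rm Var}(f)$, uniformly in $\beta$ and $\phi$.\hfill$\blacksquare$

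\subsection{The vacuum}

We now consider $\phi=0$, for which no assumption on $\V$ is needed. On $\kk$-valued cochains we use the inner product $(\cdot\,,\cdot)$ obtained by summing ${\rm Re\,tr}\,Y^\dagger Y'$ over cells, with weights $w_p$ on plaquettes. Let $d^*$ be the adjoint of $d$.

\begin{lemma}
\label{lem:hodge}
A square summable 1-cochain $a$ orthogonal to $\ker d$ satisfies $\|a\|\leq C\|da\|$.
\end{lemma}
\begin{proof}
By orthogonality, (\ref{Lambda}) and (\ref{N}),
\[
\|a\|\leq\|a+d\Theta a\|=\|Ma-Nda\|\leq\tfrac12\|a\|+C\|da\|\,.
\]
\end{proof}

Let $\mathcal P$ be the orthogonal projection onto the coboundaries of square summable 1-cochains. This is the \emph{Dirichlet propagator} of the Maxwell field strength. Indeed, for the weight $e^{-\beta\|da\|^2}$ with $a=0$ outside a finite set of links, the covariance of $\sqrt{2\beta}\,da$ is the projection onto the coboundaries of such $a$, and these projections increase to $\mathcal P$.

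Fix a site $o$ and a shortest path $\varrho_x$ from $o$ to each site $x$. For a plaquette $p$ based at $x$, the curvature as seen from $o$ is
\[
F_p=\Log\big(W(\varrho_x)\,W(\partial p)\,W(\varrho_x)^{-1}\big)\,.
\]

\begin{theorem}
\label{th:vacuum}
In theorem~\ref{th:flux}, let $K$ be semisimple. The state $\mu_0$ has the following properties.\\
(1) Almost surely, $\Psi^k(W)$ converges link by link to a flat field $W^\infty$, and
\[
\int|W_e-W^\infty_e|^2\,d\mu_0\leq C\log\beta/\beta\,.
\]
The map $W\mapsto W^\infty$ commutes with translations and gauge transformations.\\
(2) As $\beta\to\infty$, the field $\sqrt{2\beta}\,F$ converges in law to the centred Gaussian $\kk$-valued 2-cochain with covariance $\mathcal P$.
\end{theorem}
\begin{proof}
Here $B=1$. By (\ref{move}), (\ref{close}) and (\ref{iterate}),
\[
\|\Psi^{k+1}(W)_e-\Psi^k(W)_e\|_2\leq C\En(\nu_k)^{1/2}\leq C\,2^{-k}\eta\,.
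\]
This is summable and $\En(\nu_k)\to0$, which proves (1).

For (2), note that $\mu^{(0)}$, $\HB$ and the construction (\ref{gamma}) respect constant gauge transformations in $K$. In a state invariant under these, $\bar a=0$ by semisimplicity, so we can take $\psi=0$ in the proof of theorem~\ref{th:contract}. By induction, all $\nu^{(n)}$ and their limit $\nu$ are invariant under constants, and $\bar a=0$ in $\nu$. Since $\mu_0$ is the gauge average of $\nu$, functions invariant under all $\gamma$ with $\gamma_o=1$ have the same joint law in $\mu_0$ and $\nu$.

Fix a finitely supported $\kk$-valued 2-cochain $\omega$. Constants may now depend on $\omega$. By lemma~\ref{lem:hodge}, the operator $\mathcal T=1-d^*d/\|d\|^2$ has norm $\theta<1$ on $(\ker d)^\perp$. Put
\[
n=\lceil\sqrt{\log\beta}\,\rceil\,,\qquad\xi=\|d\|^{-2}\sum_{j<n}\mathcal T^jd^*\omega\,,\qquad b=d^*(\omega-d\xi)=\mathcal T^nd^*\omega\,.
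\]
Then $\xi$ is bounded in $\ell^2$, is supported within distance $Cn$ of $o$, and $d\xi\to\mathcal P\omega$ as $\beta\to\infty$. For $f\in\ell^2(G)$, equivariance gives
\[
\Big\|\sum_gf(g)\,gb\Big\|=\Big\|\mathcal T^nd^*\sum_gf(g)\,g\omega\Big\|\leq C\theta^n\|f\|\,.
\]
So each component of $g\mapsto b(ge_0)$ has convolution norm at most $C\theta^n$. By (\ref{gap}) without absolute values,
\begin{equation}
\|(da,\omega-d\xi)\|_{L^2(\nu)}=\|(a,b)\|_{L^2(\nu)}\leq C\theta^n\eta=o(\beta^{-1/2})\,. \label{tail}
\end{equation}

Let $v$ be the vector field on $K^E$ given by $vW_e=W(\varrho_x)^{-1}\xi_eW(\varrho_x)\,W_e$ for $e=(x,y)$. It moves finitely many links. The functions $v\Sa$, $v^2\Sa$ and $F_p$ are invariant under gauge transformations with $\gamma_o=1$, so we may estimate them in $\nu$. Let $R$ be the sum of the $r_e$ over all links within distance $Cn$ of $o$. There are $\beta^{o(1)}$ such links, so $\int R^2d\nu\leq\beta^{-1+o(1)}$.

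Both $v\Sa$ and $v^2\Sa$ are sums of $\beta^{o(1)}$ traces of products of $O(n)$ matrices, all but boundedly many of them unitary. Their derivatives up to second order are therefore bounded by $\beta^{o(1)}$, and so is the Haar divergence of $v$. At $W=1$ we have $v=\xi$, and $\Sa$ has a critical point with quadratic part $\|da\|^2$. Taylor's formula gives
\begin{gather*}
(F,\omega)=(da,\omega)+O(R^2)\,,\qquad v\Sa=2(da,d\xi)+O(\beta^{o(1)}R^2)\,,\\
v^2\Sa=2\|d\xi\|^2+O(\beta^{o(1)}R)\,.
\end{gather*}
These bounds hold trivially when $R$ is not small. Put $Z=\sqrt{\beta/2}\,v\Sa$. Together with (\ref{tail}) they show that, in $L^1(\mu_0)$,
\begin{equation}
\sqrt{2\beta}\,(F,\omega)-Z\to0\,,\qquad v^2\Sa\to2\|\mathcal P\omega\|^2\,. \label{Z}
\end{equation}

Since $\mu_0$ is a Gibbs state, integration by parts gives
\[
\beta\int f\,v\Sa\,d\mu_0=\int(vf+f\,{\rm div}\,v)\,d\mu_0
\]
for smooth local $f$. With $f=e^{isZ}$, the characteristic function $\varphi$ of $Z$ is seen to satisfy
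\[
\varphi'(s)=-s\,\|\mathcal P\omega\|^2\,\varphi(s)+o(1)\,,
\]
uniformly for bounded $s$. Hence $\varphi(s)\to\exp(-s^2\|\mathcal P\omega\|^2/2)$. As $\omega$ was arbitrary, (2) follows from (\ref{Z}).
\end{proof}

\noindent{\em Remark.} Parallel transport with $W^\infty$ does not depend on the path, so it identifies the colour spaces of all sites. In the gauge $W^\infty=1$ the links are close to $1$ in mean square, and a single copy of $K$ is all that remains of the gauge freedom. This is the global colour frame mentioned in the introduction.\hfill$\blacksquare$

\section{Conclusions}
\label{sec:concl}

We have shown that a routing property of the underlying group, together with residual finiteness, gives nonperturbative control of a weak coupling phase of the Yang-Mills models of Ref.~\cite{DMH}. On the hyperbolic hypercubic lattice this phase carries arbitrarily small homogeneous fluxes, which the unique strong coupling state cannot do. The phase transition therefore occurs for $SU(2)$ and $SU(3)$ with the unmodified Wilson action. The proof uses neither reflection positivity nor the centre of the gauge group.

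Several questions remain open. The transition is established as a change in the number of Gibbs states, and its order and mechanism \cite{ABTY,CDDS} are not determined. The state $\mu_0$ has the Dirichlet propagator at leading order, but we have not shown that it is the limit of finite volume measures with trivial boundary links. Exponential decay of correlations is proved only on average over shells. Three-dimensional hyperbolic space is the borderline case $Q=2$ of lemma~\ref{lem:hyp} and is not covered. Finally, $\beta_0$ depends on the lattice and on $K$. A continuum limit at fixed curvature radius would require control of this dependence under refinement.

\end{document}
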